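\documentclass[letterpaper,leqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\scat}{scat}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The Gross-Pitaevskii Equation in the Zero-Range Regime]{Resonant Interactions, Complex Couplings and the Gross-Pitaevskii Equation in the Zero-Range Regime}
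\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ bosons in $\R^3$ whose pair interaction is tuned near a zero-energy resonance. The scattering length is of order $1/N$ and has either sign, while the range is $o(1/N)$ and may be arbitrarily small. This is the regime of the Efimov effect and the Thomas collapse, in which no energy estimate is available. We prove that a smooth factorized initial state follows the Gross-Pitaevskii equation, defocusing or focusing, for as long as the solution of that equation stays regular. If the detuning from the resonance is held fixed, the result holds outside a set of detunings whose measure tends to zero. If the detuning is swept analytically and with nonzero speed, there is no exceptional set. No stability assumption and no spectral assumption on clusters of three or more particles is made. The proof compares the dynamics with a dissipative dynamics at complex detuning and returns to the real axis by harmonic measure.
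\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a Bose-Einstein condensate, a macroscopic number of bosons share one quantum state. One of the main experimental tools for working with condensates is the Feshbach resonance. A magnetic field moves a molecular level close to the two-atom threshold. This sets the size and the sign of the scattering length, and lets one change them during the experiment \cite{Cornish,Donley}. Near the resonance, the scattering length is much larger than the range of the force.

The evolution of $N$ bosons in $\R^3$ is given by
\begin{equation}\label{eq:schr}
i\partial_t\psi_N=H_N\psi_N,\qquad H_N=-\sum_{j=1}^N\Delta_{x_j}+\sum_{1\le i<j\le N}V_N(x_i-x_j).
\end{equation}
Let $\gamma_N^{(n)}$ be the $n$-particle marginal density of $\psi_N$, normalized to have trace one. The Gross-Pitaevskii theory predicts that the interaction enters only through its scattering length. If $8\pi N\scat(V_N)\to g$, then $\gamma_N^{(n)}(t)$ should converge to $|u(t)\rangle\langle u(t)|^{\otimes n}$, where
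\begin{equation}\label{eq:GPg}
i\partial_tu=-\Delta u+g|u|^2u .
\end{equation}

The mathematical theory concerns the family $V_N=N^{3\beta-1}V(N^\beta\cdot)$ with $\beta\le1$. For $V\ge0$ and $\beta=1$, the prediction was proved by Erd\"os, Schlein and Yau \cite{ESY09,ESY10}. Other proofs and rates of convergence are in \cite{Pickl15,BdOS,BS}, and a norm approximation is in \cite{COS}. Erd\"os, Schlein and Yau also asked for a proof that three-body scattering processes are negligible in the limit \cite[p.~516]{ESY07}. X.~Chen and Holmer \cite{CH} answered this question for $\beta\le1$ under higher-order energy conditions, by building all pair correlations into the BBGKY hierarchy.

Less is known when $V$ has an attractive part. The focusing equation has been derived in lower dimensions \cite{CH1D,CH2D,NN}, and in three dimensions for small $\beta$ \cite{Pickl10,Chong}. At $\beta=1$, Jeblick and Pickl \cite{JP} allow a negative part that is small enough to keep the system stable and the scattering length nonnegative. In all these works the range of $V_N$ is at least of the order of its scattering length. The Feshbach experiments raise the opposite case.

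\begin{problem}\label{prob}
Derive \eqref{eq:GPg} from \eqref{eq:schr} when the scattering length is of order $1/N$ and of either sign, and the range $R$ of the interaction is much smaller than $1/N$.
\end{problem}

This is the regime in which the interaction approaches a true point interaction \cite{AGHH}. It cannot be reached with $V_N\ge0$, because then $\scat(V_N)\le R$. It presents two difficulties.

The first is that the system need not be stable. Three resonant bosons can already have energy of order $-R^{-2}$ \cite{Thomas}, and for a purely attractive potential a product trial state gives $\inf\operatorname{spec}H_N\le-cN^2R^{-2}$. Conservation of energy therefore gives no useful bound on the solution.

The second is that three-body scattering is not a perturbation. As $R\to0$, new three-body bound states keep crossing the threshold \cite{Efimov,Yafaev}, and the low-energy three-body problem is expected to oscillate periodically in $\log R$ \cite{MF,BH}. The semibounded zero-range Hamiltonians of \cite{BCFT,FT} avoid this by adding regularizing many-body forces.

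In this paper we solve Problem \ref{prob} for smooth factorized data, with pair forces only and with no lower bound on $R$. Let $V$ and $v$ be bounded, real, radial functions supported in the unit ball, with $v\ge0$ and $|V|\le Cv$. Assume that $V$ has a zero-energy resonance: there is a bounded radial $f_*$ with
\[
(-2\Delta+V)f_*=0,\qquad f_*(x)=|x|^{-1}\quad\text{for }|x|\ge1 .
\]
The square well $V=-\frac{\pi^2}{2}1_{\{|x|\le1\}}$ is an example. In general $V$ may change sign and may have any number of bound states. We normalize $v$ by $\int vf_*^2=64\pi^2$. Let $R=R_N>0$ be any sequence with $\eps:=NR\to0$, for instance $R=N^{-\beta}$ with $\beta>1$, or $R=e^{-N}$. Set
\begin{equation}\label{eq:VN}
V_N(x)=R^{-2}\,(V-\eps\,b\,v)(x/R).
\end{equation}
The real parameter $b\ne0$ is the \emph{detuning}. It plays the role of the magnetic field and may depend on $t$. By Lemma \ref{lem:two} below,
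\[
g_N(b):=8\pi N\scat(V_N)=b^{-1}+O(\eps).
\]
The predicted limit is thus
\begin{equation}\label{eq:GP}
i\partial_tu=-\Delta u+b^{-1}|u|^2u,\qquad u(0)=\phi_0 .
\end{equation}
Throughout, $\phi_0\in\bigcap_sH^s(\R^3)$, $\|\phi_0\|_{L^2}=1$, and $\psi_N(0)=\phi_0^{\otimes N}$.

\begin{theorem}[Main Theorem I]\label{thm:I}
Let $I\subset\R\setminus\{0\}$ be a compact interval. Suppose that for each constant $b\in I$, equation \eqref{eq:GP} has a solution $u_b\in C([0,T];H^2)$. Let $\gamma^{(n)}_{N,b}$ be the marginals of the solution of \eqref{eq:schr}, \eqref{eq:VN}. Then for every $n\ge1$,
\[
\lim_{N\to\infty}\ \sup_{0\le t\le T}\ \int_I\Tr\left|\gamma^{(n)}_{N,b}(t)-|u_b(t)\rangle\langle u_b(t)|^{\otimes n}\right|db=0 .
\]
\end{theorem}

For $b>0$ the time $T$ is arbitrary. For $b<0$ it can be any time before blow-up. One expects that some detunings really have to be removed, since an Efimov state at the threshold produces a loss resonance in experiments \cite{Kraemer}. We do not prove this, and we do not locate the exceptional set. Our second theorem shows that the exceptional set disappears once the detuning is swept, although the number of three-body thresholds below or within the sweep is not restricted in any way.

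\begin{theorem}[Main Theorem II]\label{thm:II}
Let $b(t)$ be real analytic near $[0,T]$, with $b(t)\neq0$ and $b'(t)\ne0$ on $[0,T]$. Suppose that \eqref{eq:GP} has a solution $u\in C([0,T];H^2)$. Then for every $n\ge1$,
\[
\lim_{N\to\infty}\ \sup_{0\le t\le T}\ \Tr\left|\gamma^{(n)}_{N}(t)-|u(t)\rangle\langle u(t)|^{\otimes n}\right|=0 .
\]
Moreover, the number of particles outside the condensate stays bounded in probability. Let $\phi(t)$ solve \eqref{eq:GP} with $b^{-1}$ replaced by $g_N(b(t))$, and let $\cN_+=\sum_{j=1}^N(1-|\phi(t)\rangle\langle\phi(t)|)_j$. Then
\begin{equation}\label{eq:tight}
\lim_{m\to\infty}\ \limsup_{N\to\infty}\ \sup_{0\le t\le T}\ \|1(\cN_+>m)\psi_N(t)\|=0 .
\end{equation}
\end{theorem}

We are not aware of an earlier derivation of \eqref{eq:GPg} from \eqref{eq:schr} with a range much smaller than the scattering length. The proof gives more than convergence of the marginals. In Theorem \ref{thm:II}, for instance, it approximates $\psi_N(t)$ in $L^2(\R^{3N})$, to any prescribed accuracy, by the $N$-particle component of a quasi-free state. Such a state is determined by a condensate and a pair kernel. In this sense all scattering processes of three or more particles are negligible.

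\begin{remark}
The resonance is used only through Lemma \ref{lem:two}. If $R=1/N$, the bounds in that lemma hold for any $V$, resonant or not, as long as $b$ stays in a compact interval on which $\scat(V-bv)$ is finite. Both theorems therefore also hold at $\beta=1$ for bounded, compactly supported, radial potentials of any sign and size, with $b^{-1}$ replaced by $8\pi\scat(V-bv)$. Hard cores are not covered.
\end{remark}

\subsection{Organization of the Paper}

In \S\ref{sec:approx} we construct an approximate solution $\Psi$ of \eqref{eq:schr}. It does not solve the equation up to a small $L^2$ error. Part of its error is supported where two particles are within distance $R$, and the $L^2$ norm of that part may blow up as $R\to0$. In the language of point interactions, this part is a violation of the contact condition. We only show that the violation is small in $L^2$ of the collision planes.

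Such an error becomes harmless if the detuning has a positive imaginary part $\delta$. The evolution is then a contraction, and it dissipates exactly the norm that is dual to the error, however unstable $H_N$ may be. For $\delta$ slightly below $1/N$, the dissipation absorbs the error and yet removes almost no mass. The dissipative evolution is an average of evolutions at nearby detunings, as in Lloyd's formula for Cauchy disorder \cite{Lloyd}. An average of vectors in the unit ball can be close to a unit vector only if most of them are. This proves Theorem \ref{thm:I} in \S\ref{sec:I}. The argument is related to spectral averaging \cite{SW}.

For a sweep, a shift of the detuning is a shift of time. Averaging therefore changes only the initial and the final time, and we can undo this change by a continuity estimate on very short time intervals. This proves Theorem \ref{thm:II} in \S\ref{sec:II}.

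The error estimates for $\Psi$ are proved in \S\ref{sec:est}, and three auxiliary lemmas in Appendix \ref{app}. The quasi-free part of $\Psi$ follows the coherent state method \cite{RS} with pair excitations \cite{GMM,BdOS}. The need for a cubic correction is known from the repulsive case \cite{COS}. Here the correction must also contain the Efimov physics. We write it as the potential of a charge on the collision planes, as in \cite{MF}, and we obtain the high-frequency part of this charge from the three-body equation at a complex detuning. All we use about that equation is self-adjointness.

\section{An Approximate Solution with Resonant Correlation Structure}\label{sec:approx}

We prepare both theorems at once. In \emph{Case I}, $b\in I$ is constant and $\cI=[0,T]$. In \emph{Case II}, $b=b(t)$ and $\cI=[-\tau_0,T+\tau_0]$ for a small $\tau_0>0$. A dot denotes $\partial_t$, and $N$ is always large.

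We fix a small $\ell>0$, which is sent to zero after $N\to\infty$. Constants in $\lesssim$ and $O(\cdot)$ may depend on $\ell$ and on the data of the theorems, but not on $N$, $R$, $t\in\cI$ or $b\in I$. Constants called $C_0$ are also independent of $\ell$. For $x,y\in\R^3$ we write $r=x-y$ and $X=(x+y)/2$, so that $\Delta_x+\Delta_y=2\Delta_r+\frac12\Delta_X$.

\subsection{The Condensate and the Pair Kernel}

Put $\nu(r)=R^{-3}v(r/R)$ and $\theta(r)=(V/v)(r/R)$, with $\theta=0$ where $\nu=0$. Then
\[
V_N=R\,\vartheta\,\nu,\qquad \vartheta=\theta-\eps b,\qquad |\vartheta|\lesssim1,\qquad \int\nu\lesssim1 .
\]

\begin{lemma}\label{lem:two}
There is a radial $f$ with $(-2\Delta+V_N)f=0$ and $f(r)=1-\scat(V_N)/|r|$ for $|r|\ge R$. We have $g_N(b)=\Gamma(\eps b)/b$, where $\Gamma$ is analytic near $0$ and $\Gamma(0)=1$. The functions $\eps f$ and $\eps\partial_bf$ are uniformly bounded on $|r|\le R$. If $d=\eps\vartheta f$ and $D=NV_Nf=d\nu$, then
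\begin{equation}\label{eq:D}
\int D=g_N(b),\qquad N(1-f)=\frac1{8\pi|\cdot|}*D .
\end{equation}
\end{lemma}

From now on $g=g_N(b)$, and $\phi$ solves
\[
i\dot\phi=-\Delta\phi+h,\qquad h=g|\phi|^2\phi,\qquad\phi(0)=\phi_0 .
\]
Since $H^2(\R^3)$ is an algebra, the standard local theory applies. It shows that $\phi$ exists on $\cI$ if $\tau_0$ is small, and that $\phi-u\to0$ in $L^2$, uniformly on $[0,T]$ and in $b\in I$. It also shows that $\phi$, $\dot\phi$, $\ddot\phi$ and, in Case I, $\partial_b\phi$ are uniformly bounded in every $H^s$.

Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Set
\[
\omega(r)=\chi(|r|)N(1-f(r)),\qquad k_0(x,y)=-\omega(r)\phi(X)^2,\qquad \fh=-\Delta+2g|\phi|^2 .
\]
We identify kernels on $\R^6$ with operators on $L^2(\R^3)$.

\begin{lemma}\label{lem:ric}
There is a symmetric kernel $k_1\in C(\cI;H^2(\R^6))\cap C^1(\cI;L^2)$ with $\|k_1\|_{H^2}+\|\dot k_1\|_{L^2}\lesssim1$ such that $k=k_0+k_1$ satisfies
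\begin{equation}\label{eq:ric}
\left\|i\dot k-(\fh_x+\fh_y)k-g\,k\bar\phi^2k-D(r)\phi(X)^2\right\|_{L^2(\R^6)}\lesssim R^{1/2}.
\end{equation}
Moreover $(1-\|k\|_{\rm op})\gtrsim1$ and $\|k(0)\|_{L^2}\le C_0\ell^{1/2}$.
\end{lemma}

\subsection{Polynomials over a Quasi-free State}

We work in the bosonic Fock space over $L^2(\R^3)$, with vacuum $\Omega$, number operator $\cN$ and projections $P_n=1(\cN=n)$. Write $\zeta_x=a_x^*$. By a \emph{polynomial} we mean a sum
\[
F=\sum_m\int F_m(z_1,\dots,z_m)\,\zeta_{z_1}\cdots\zeta_{z_m}\,dz
\]
with symmetric $F_m\in L^2$ and with degree bounded by an absolute constant. Put $\|F\|=\|F\Omega\|$ and $\partial_xF=[a_x,F]$. Then
\begin{equation}\label{eq:poly}
\|FG\|\lesssim\|F\|\|G\|,\quad \int\|\partial_xF\|^2dx\lesssim\|F\|^2,\quad \Big\|\int\zeta_xF(x)dx\Big\|^2\lesssim\int\|F(x)\|^2dx .
\end{equation}
For a polynomial-valued function $q(x,y)$ and an $N$-body wave function $\psi$, define
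\[
\|q\|_\nu^2=\iint\nu(r)\|q(x,y)\|^2,\qquad
|\psi|_\nu^2=\sum_{i<j}\langle\psi,\nu(x_i-x_j)\psi\rangle=\frac12\iint\nu(r)\|a_xa_y\psi\|^2 .
\]

Let $K=\frac12\iint k\,\zeta_x\zeta_y$ and $(k\zeta)(x)=\int k(x,z)\zeta_z\,dz$. Let $W=\exp(\sqrt N(a^*(\phi)-a(\phi)))$ be the Weyl operator. Define a scalar $c(t)$ by
\begin{equation}\label{eq:c}
\frac{i\dot c}c=-\frac{Ng}2\int|\phi|^4+\frac g2\int\bar\phi(x)^2k_1(x,x)\,dx,\qquad c(0)=\sqrt{N!}\,e^{N/2}N^{-N/2}.
\end{equation}
The first term on the right is real and the second is bounded by the trace theorem. Hence $|c|\lesssim N^{1/4}$ by Stirling's formula. For a polynomial $F$ we set
\[
[F]_n=c\,P_nWFe^K\Omega .
\]
With $\tilde\zeta_x=\zeta_x+\sqrt N\bar\phi(x)$ and $m_x=\sqrt N\phi(x)+(k\zeta)(x)$, the commutation relations give
\begin{equation}\label{eq:rules}
a_x^*[F]_{n-1}=[\tilde\zeta_xF]_n,\qquad a_x[F]_n=[(\partial_x+m_x)F]_{n-1}.
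\end{equation}

\begin{lemma}\label{lem:proj}
For all $n$ we have $\|[F]_n\|\lesssim\|F\|$. Also $\|\cN_+^{1/2}[F]_N\|\lesssim\|F\|$, and at $t=0$, $\|[1]_N-\phi_0^{\otimes N}\|\le C_0\ell^{1/2}$.
\end{lemma}

\subsection{The Corrector}

We use three scales,
\[
\kappa=N^{1/10},\qquad\Lambda=N^{2/3},\qquad\eta=N^{-1/2}.
\]
A \emph{charge} is a polynomial-valued function $q(x,y)=q(y,x)$ of degree at most two with $\|q\|_\nu<\infty$. Let $\cL=\int\zeta_x(-\Delta_x)\partial_x\,dx$ be the kinetic energy acting on polynomials. Define
\begin{equation}\label{eq:GM}
\cG q=(\cL+\kappa^2)^{-1}\frac12\iint\nu(r)\,q(x,y)\,\zeta_x\zeta_y,\qquad(\cM q)(x,y)=\partial_x\partial_y\,\cG q .
\end{equation}

The first charge is explicit. For a kernel on $\R^6$, let $\flat$ denote the action of a fixed smooth radial Fourier multiplier, rescaled so that it equals $1$ for frequencies below $\Lambda$ and vanishes above $2\Lambda$. Set
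\[
j(X)=2\sqrt N\phi(X)(k^\flat\zeta)(X)+(k^\flat\zeta)(X)^2+k_1^\flat(X,X),\qquad q_1=N^{-1}d(r)\,j(X).
\]

The second charge answers the three-body source that $j$ leaves out,
\[
s=\sqrt N\left(\phi(x)(k_0\zeta)(y)+\phi(y)(k_0\zeta)(x)-2\phi(X)(k_0^\flat\zeta)(X)\right).
\]
Let $\fX$ be the Hilbert space of charges that are homogeneous of degree one, with norm $\|\cdot\|_\nu$. For each $N$, the operator $\cM$ is bounded and nonnegative on $\fX$, because
\[
\langle q',\cM q\rangle_\nu=\Big\langle\iint\nu q'\zeta_x\zeta_y\,\Omega,\ \cG q\,\Omega\Big\rangle .
\]
Let $\Pi$ be the orthogonal projection onto frequencies larger than $\kappa$ in the variable $X$, and let $\Pi^\perp=1-\Pi$. It commutes with multiplication by $\theta$. Put $M=R\,\Pi\cM\Pi$, and let $\Pi_M$ project onto the closure of the range of $M$. On that subspace,
\[
\cK=\eps^{-1}\left(M^{-1}+\Pi_M\theta\,\Pi_M\right)
\]
is self-adjoint. It does not depend on $t$ or $b$. With $\tilde b=b+i\eta$ and $\tilde\vartheta=\theta-\eps\tilde b$, define
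\begin{equation}\label{eq:Z}
Z=\Pi s-\eps^{-1}(\cK-\tilde b)^{-1}\Pi_M\tilde\vartheta\,\Pi s,\qquad q_2=R\,\tilde\vartheta Z,\qquad\varrho=N^{-1/2}\eps\|Z\|_\nu .
\end{equation}

Our approximate solution is
\[
\Psi=[1+S]_N,\qquad S=-\cG(q_1+q_2).
\]
For fixed $N$, the kernels $\phi$, $k$ and those of $S$ lie in $C_tH^2\cap C^1_tL^2$, and $e^K\Omega$ has all moments of $\cN$. Hence $\Psi\in C(\cI;H^2(\R^{3N}))\cap C^1(\cI;L^2)$.

\begin{proposition}\label{prop:main}
There are a polynomial $E$ and a polynomial-valued function $B$ such that
\begin{equation}\label{eq:res}
(i\partial_t-H_N)\Psi=[E]_N-\frac R2\iint\nu(r)\,a_x^*a_y^*[B(x,y)]_{N-2},\qquad\|E\|+\|B\|_\nu\lesssim N^{-1/20}+\varrho .
\end{equation}
We have $\varrho\lesssim N^{1/6}$ and
\begin{equation}\label{eq:rho}
\int_I\varrho^2\,db\lesssim N^{-1/6}\ \text{ in Case I},\qquad\int_{\cI}\varrho^2\,dt\lesssim N^{-1/6}\ \text{ in Case II}.
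\end{equation}
Moreover,
\begin{equation}\label{eq:more}
\|S\|\lesssim N^{-1/3},\qquad\|\dot\Psi\|\lesssim N,\qquad R\,|\Psi|_\nu\lesssim1 .
\end{equation}
\end{proposition}

We prove the proposition in \S\ref{sec:est}. Together with Lemma \ref{lem:proj}, it gives
\begin{equation}\label{eq:init}
\|\Psi\|+\|\cN_+^{1/2}\Psi\|\lesssim1,\qquad\|\Psi(0)-\phi_0^{\otimes N}\|\le C_0\ell^{1/2}+o(1).
\end{equation}

\section{Proof of Theorem \ref{thm:I}}\label{sec:I}

The first two subsections apply to both cases. Let $0<\delta\le1/N$, and let $\sigma$ range over the half disc $\{|\sigma|\le2\delta,\ \im\sigma\ge0\}$. Put
\[
b_\sigma=b+\sigma\ \text{ in Case I},\qquad b_\sigma(t)=b(t\pm\sigma)\ \text{ in Case II},
\]
where $\pm$ is the sign of $b'$. In both cases $\im b_\sigma\gtrsim\im\sigma$ and $|b_\sigma-b|\lesssim|\sigma|$. The Hamiltonian with detuning $b_\sigma$ is
\[
H_{N,\sigma}=H_N-NR^2(b_\sigma-b)\sum_{i<j}\nu(x_i-x_j).
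\]
For fixed $N$ it is a bounded perturbation of the Laplacian, analytic in $\sigma$, with nonpositive imaginary part. By the Dyson series, its propagator $U_\sigma(t_2,t_1)$ is analytic in $\sigma$. It is a contraction for $t_1\le t_2$. For $t_1\le t_2$ in $\cI$ we write
\begin{equation}\label{eq:Ups}
\Upsilon=N\delta+\frac1{N\delta}\int_{t_1}^{t_2}(N^{-1/20}+\varrho)^2dt .
\end{equation}

\subsection{Estimate at Complex Detuning}

\begin{lemma}\label{lem:diss}
We have
\[
\|U_{i\delta}(t_2,t_1)\Psi(t_1)-\Psi(t_2)\|^2\lesssim\Upsilon,\qquad\big|\|\Psi(t_2)\|^2-\|\Psi(t_1)\|^2\big|\lesssim\Upsilon^{1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:res}, Lemma \ref{lem:proj} and the Cauchy-Schwarz inequality, every $N$-body wave function $\psi$ satisfies
\begin{equation}\label{eq:pair}
|\langle\psi,(i\partial_t-H_N)\Psi\rangle|\lesssim\|\psi\|\|E\|+R|\psi|_\nu\|B\|_\nu .
\end{equation}
Let $\psi(t)=\Psi(t)-U_{i\delta}(t,t_1)\Psi(t_1)$. Then
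\[
i\dot\psi=H_{N,i\delta}\psi+(i\partial_t-H_N)\Psi+(H_N-H_{N,i\delta})\Psi .
\]
We use $\frac d{dt}\|\psi\|^2=2\im\langle\psi,i\dot\psi\rangle$ and $R|\Psi|_\nu\lesssim1$. For some $c_1>0$ this gives
\begin{align*}
\frac d{dt}\|\psi\|^2&\le-c_1N\delta\,R^2|\psi|_\nu^2+C\|\psi\|\|E\|+CR|\psi|_\nu\left(\|B\|_\nu+N\delta\right)\\
&\le C\left(\|\psi\|^2+\|E\|^2+\frac{\|B\|_\nu^2}{N\delta}+N\delta\right).
\end{align*}
Gronwall's inequality proves the first claim. For the second, use \eqref{eq:pair} with $\psi=\Psi$. Since $H_N$ is self-adjoint, we get $|\frac d{dt}\|\Psi\|^2|\lesssim N^{-1/20}+\varrho$.
\end{proof}

\subsection{Return to the Real Axis}

\begin{proposition}\label{prop:avg}
We have
\[
\frac1{2\delta}\int_{-\delta}^{\delta}\|U_\tau(t_2,t_1)\Psi(t_1)-\Psi(t_2)\|\,d\tau\lesssim\Upsilon^{1/4}.
\]
\end{proposition}

\begin{proof}
Let $\mathfrak m$ be the harmonic measure on the boundary of the half disc, seen from $i\delta$. It is a probability measure. By scaling, its density on $[-\delta,\delta]$ is at least $c_2/\delta$ for an absolute constant $c_2>0$. Write $\Psi_j=\Psi(t_j)$. By analyticity, $U_{i\delta}\Psi_1=\int U_\sigma\Psi_1\,d\mathfrak m(\sigma)$. Since $\|U_\sigma\Psi_1\|\le\|\Psi_1\|$,
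\begin{align*}
\int\|U_\sigma\Psi_1-\Psi_2\|^2d\mathfrak m(\sigma)&\le\|\Psi_1\|^2+\|\Psi_2\|^2-2\re\langle\Psi_2,U_{i\delta}\Psi_1\rangle\\
&=\|\Psi_1\|^2-\|\Psi_2\|^2+2\re\langle\Psi_2,\Psi_2-U_{i\delta}\Psi_1\rangle .
\end{align*}
By Lemma \ref{lem:diss} this is $O(\Upsilon^{1/2})$. Restrict the integral to $[-\delta,\delta]$ and apply the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Convergence of the Marginals}

Let $\psi$ be a normalized symmetric wave function with marginals $\gamma_\psi^{(n)}$. We use the standard bound
\begin{equation}\label{eq:marg}
\Tr\left|\gamma^{(n)}_\psi-|\phi\rangle\langle\phi|^{\otimes n}\right|\le2\sqrt{n/N}\,\|\cN_+^{1/2}\psi\|\le2\sqrt n\,\|\psi-\Psi\|+O(N^{-1/2}).
\end{equation}
The second inequality follows from $\cN_+\le N$ and \eqref{eq:init}.

Consider Case I. Fix $t\in[0,T]$, and let $A(b)\in[0,2]$ be the integrand in Theorem \ref{thm:I}. Take $\delta=N^{-21/20}$. For real $\tau$, the operator $U_\tau(t,0)$ is the unitary evolution at detuning $b+\tau$. The solution $u_b(t)$ is uniformly continuous in $b$. Hence, if $b,b+\tau\in I$ and $|\tau|\le\delta$, then \eqref{eq:init} and \eqref{eq:marg} give
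\[
A(b+\tau)\le2\sqrt n\,\|U_\tau(t,0)\Psi(0)-\Psi(t)\|+2\sqrt n\,C_0\ell^{1/2}+o(1),
\]
where $\Psi$ is built at detuning $b$. We average over $\tau$ and integrate over $b$. The points within $\delta$ of the ends of $I$ contribute at most $4\delta$ to $\int_IA$. By \eqref{eq:rho} we have $\int_I\Upsilon\,db\lesssim N^{-1/20}$. Proposition \ref{prop:avg} and H\"older's inequality therefore yield
\[
\int_IA(b)\,db\le O(N^{-1/80})+2\sqrt n\,C_0|I|\,\ell^{1/2}+o(1),
\]
uniformly in $t$. Letting $N\to\infty$ and then $\ell\to0$ proves Theorem \ref{thm:I}. \qed

\section{Proof of Theorem \ref{thm:II}}\label{sec:II}

Let $U(t_2,t_1)$ be the unitary propagator of $H_N(t)$, and put
\[
\mathsf d(t_1,t_2)=\|U(t_2,t_1)\Psi(t_1)-\Psi(t_2)\|=\|U(0,t_1)\Psi(t_1)-U(0,t_2)\Psi(t_2)\| .
\]
The second expression shows that $\mathsf d$ is symmetric and obeys the triangle inequality. We will show that $\mathsf d(t_1,t_2)\to0$ first for $|t_2-t_1|\le\delta_1$, then for $|t_2-t_1|\le\delta_2$, and finally for all $t_1,t_2\in[0,T]$. Here
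\[
\delta_1=N^{-3/2},\qquad\delta_2=N^{-21/20}.
\]

\subsection{Step I: Very Short Times}

On the shortest scale we can cut out all collisions, so that the interaction plays no role.

\begin{lemma}\label{lem:short}
If $t_1,t_2\in\cI$ and $|t_2-t_1|\le\delta_1$, then $\mathsf d(t_1,t_2)\lesssim N^{-1/20}$.
\end{lemma}

\begin{proof}
Let $L=N^{-7/10}>R$ and $\chi_1(r)=\chi(|r|)^{200}$. Then $|\nabla\chi_1|+|\Delta\chi_1|\lesssim\chi_1^{99/100}$. On $\R^{3N}$ define
\[
\Sigma=\sum_{i<j}\chi_1\Big(\frac{x_i-x_j}L\Big),\qquad\Theta=\chi(2\Sigma).
\]
Thus $\Theta=0$ if some $|x_i-x_j|\le L$, and $\Theta=1$ if all $|x_i-x_j|\ge2L$. On $\{\Sigma\le1\}$, H\"older's inequality gives $\sum_{i<j}\chi_1((x_i-x_j)/L)^{99/100}\le N^{1/50}$. Hence
\[
|\nabla\Theta|^2+|\Delta\Theta|\lesssim L^{-2}N^{1/25}=N^{36/25}.
\]

Write $\Psi=\Psi(t_1)$. The potential and the last term of the equation in \eqref{eq:res} vanish on the support of $\Theta$. Hence $\|\Theta\Delta\Psi\|\le\|\dot\Psi\|+\|[E]_N\|\lesssim N$. Integration by parts gives
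\[
\|\Theta\nabla\Psi\|^2\le\|\Theta\Delta\Psi\|\|\Psi\|+2\|\nabla\Theta\|_\infty\|\Psi\|\|\Theta\nabla\Psi\| ,
\]
so $\|\Theta\nabla\Psi\|^2\lesssim N^{36/25}$. It follows that for every $t$,
\[
\|H_N(t)\Theta^2\Psi\|=\|\Delta(\Theta^2\Psi)\|\lesssim N^{36/25}.
\]
Therefore $\|(U(t_2,t_1)-1)\Theta^2\Psi\|\lesssim\delta_1N^{36/25}=N^{-3/50}$.

It remains to remove the cutoff. By \eqref{eq:rules}, $a_xa_y[1]_N=[m_xm_y+k(x,y)]_{N-2}$. We have $\sup_x\|m_x\|^2+\int\|m_x\|^2dx\lesssim N$ and $|\omega(r)|\lesssim|r|^{-1}$, and $k_1$ has bounded traces in $L^2$ on the planes $r=\text{const}$. Thus
\[
\|(1-\Theta^2)[1]_N\|^2\lesssim\iint_{|r|\le2L}\|m_xm_y+k(x,y)\|^2\lesssim N^2L^3+L\lesssim N^{-1/10}.
\]
Finally, $\|\Psi-[1]_N\|\lesssim N^{-1/3}$ and $\|\Psi(t_2)-\Psi(t_1)\|\lesssim N\delta_1$ by \eqref{eq:more}.
\end{proof}

\subsection{Step II: Shifting Time}

For real $\tau$ we have $U_{\pm\tau}(t_2,t_1)=U(t_2+\tau,t_1+\tau)$. Since $\|\dot\Psi\|\lesssim N$,
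\[
\mathsf d(t_1+\tau,t_2+\tau)\le\|U_{\pm\tau}(t_2,t_1)\Psi(t_1)-\Psi(t_2)\|+CN|\tau| .
\]
We combine this with the triangle inequality and average over $|\tau|\le\delta$. If $t_1\le t_2$ and $[t_1-\delta,t_2+\delta]\subset\cI$, Proposition \ref{prop:avg} gives
\begin{equation}\label{eq:boot}
\mathsf d(t_1,t_2)\lesssim\Upsilon^{1/4}+\sup_{|\tau|\le\delta}\big(\mathsf d(t_1,t_1+\tau)+\mathsf d(t_2,t_2+\tau)\big).
\end{equation}

\subsection{Step III: Conclusion}

First let $t_1,t_2\in[-\tau_0/2,T+\tau_0/2]$ with $0\le t_2-t_1\le\delta_2$, and use \eqref{eq:boot} with $\delta=\delta_1$. The pointwise bound $\varrho\lesssim N^{1/6}$ gives
\[
\Upsilon\lesssim N^{-1/2}+N^{1/2}\delta_2N^{1/3}\lesssim N^{-13/60}.
\]
With Lemma \ref{lem:short} we obtain $\mathsf d(t_1,t_2)\lesssim N^{-1/20}$.

Next use \eqref{eq:boot} with $t_1=0$, $t_2=t\in[0,T]$ and $\delta=\delta_2$. Now \eqref{eq:rho} gives $\Upsilon\lesssim N^{-1/20}$, and the supremum has just been estimated. Hence $\mathsf d(0,t)\lesssim N^{-1/80}$. By \eqref{eq:init},
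\begin{equation}\label{eq:norm}
\limsup_{N\to\infty}\ \sup_{0\le t\le T}\|\psi_N(t)-\Psi(t)\|\le C_0\ell^{1/2}.
\end{equation}
By \eqref{eq:more}, the same holds with the projected quasi-free state $[1]_N$ in place of $\Psi$.

Since $\ell$ is arbitrary and $\phi\to u$, the convergence of the marginals follows from \eqref{eq:marg}. Also, \eqref{eq:init} gives $\|1(\cN_+>m)\Psi\|\lesssim m^{-1/2}$. We insert this into \eqref{eq:norm} and let $m\to\infty$, and then $\ell\to0$. This proves \eqref{eq:tight} and completes the proof of Theorem \ref{thm:II}. \qed

\section{Trace and Resolvent Estimates}\label{sec:est}

In this section we prove Proposition \ref{prop:main}. We use $R\le1/N$ freely.

\subsection{Bounds on the Kernels}

The function $|r|^{-1}$ differs from its translate by $y$ by $C|y|^{1/2}$ in $L^2(\R^3)$. By \eqref{eq:D} and Lemma \ref{lem:ric}, it follows that for $y\in\R^6$,
\begin{equation}\label{eq:k1}
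\sup_x\|k(x,\cdot)\|_{L^2}+\|\langle\nabla_1+\nabla_2\rangle^2k\|_{L^2}\lesssim1,\qquad\|k(\cdot+y)-k\|_{L^2}\lesssim|y|^{1/2}.
\end{equation}
Here $\nabla_1$ and $\nabla_2$ act on the two arguments of $k$. The same bounds hold for $k^\flat$. They imply
\begin{equation}\label{eq:k2}
\|k-k^\flat\|_{L^2}\lesssim\Lambda^{-1/2},\qquad\|k^\flat\|_{H^{7/6}}\lesssim\Lambda^{2/3},\qquad\|\langle\nabla_1\rangle^{-2}(k-k^\flat)\|_{L^2}\lesssim\Lambda^{-2}.
\end{equation}
For the last bound, note that $\Lambda\lesssim\langle p_1\rangle\langle p_1+p_2\rangle$ on the Fourier support of $k-k^\flat$. Both \eqref{eq:k1} and \eqref{eq:k2} also hold for $k_0$, $\dot k_0$ and, in Case I, $\partial_bk_0$.

We measure $j$ by the norms of its kernels in all their variables, including $X$. The parts of degree zero and two are bounded in $L^2$ and have frequencies $\lesssim\Lambda$. The time derivative of $k_1^\flat(X,X)$ is $O(\Lambda^{3/2})$ in $L^2$ by Bernstein's inequality. Thus
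\begin{equation}\label{eq:j}
\|j\|_{L^2}\lesssim\sqrt N,\qquad\|j\|_{H^{7/6}}\lesssim\sqrt N\Lambda^{2/3}+\Lambda^{7/6}\lesssim N^{17/18},\qquad\|\partial_tj\|_{L^2}\lesssim N .
\end{equation}
In particular $\|q_1\|_\nu\lesssim N^{-1/2}$ and $\|\dot q_1\|_\nu\lesssim1$.

For the source $s$, \eqref{eq:k1} and \eqref{eq:k2} give
\begin{equation}\label{eq:s}
\|s\|_\nu+\|\dot s\|_\nu\lesssim\sqrt N(R^{1/2}+\Lambda^{-1/2})\lesssim N^{1/6},
\end{equation}
and the same bound holds for $\partial_bs$ in Case I. Up to an error $O(\sqrt NR)$, the kernel of $s$ is the sum of two terms. One is $\sqrt N$ times the second difference of $\phi(X)k_0(X,z)$ in $X$, with step $r/2$. The other is $2\sqrt N\phi(X)(k_0-k_0^\flat)(X,z)$. Hence
\begin{equation}\label{eq:slow}
\|\Pi^\perp s\|_\nu\lesssim\sqrt N(\kappa R+\kappa^2\Lambda^{-2})\lesssim N^{-2/5}.
\end{equation}

\subsection{Estimates for the Potential of a Charge}

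\begin{lemma}\label{lem:green}
For every charge $q$ we have $\|\cG q\|\lesssim\kappa^{-1/2}\|q\|_\nu$. Moreover,
\[
\|\cM q_1-(1-f)j\|_\nu\lesssim N^{-1/18},\qquad\|\Pi^\perp\cM\Pi\|_{\fX\to\fX}\lesssim\kappa^{7/6}.
\]
\end{lemma}

\begin{proof}
We may treat each degree $m\le2$ separately. Let $q(r,X,z)$, with $z\in\R^{3m}$, be the kernel of $q$. Put
\[
w=(-\Delta_x-\Delta_y-\Delta_z+\kappa^2)^{-1}(\nu q),
\]
so that $\cG q=\frac12\int w\,\zeta_x\zeta_y\zeta_{z_1}\cdots\zeta_{z_m}$. Let $p=(p_X,p_z)$ be dual to $(X,z)$, and let $2\mu^2=\frac12|p_X|^2+|p_z|^2+\kappa^2$. Then
\begin{equation}\label{eq:w}
\hat w(r,p)=\int\frac{e^{-\mu|r-r'|}}{8\pi|r-r'|}\,\nu(r')\,\hat q(r',p)\,dr' .
\end{equation}
Minkowski's inequality and $\int\nu\lesssim1$ give
\begin{equation}\label{eq:gain}
\|\hat w(\cdot,p)\|_{L^2}\lesssim\mu^{-1/2}\|\hat q(\cdot,p)\|_{L^2(\nu)} .
\end{equation}
Since $\mu\gtrsim\kappa$, this proves the first claim.

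Write $\cM=\cM_{\rm d}+\cM_{\rm o}$. The \emph{diagonal part} $\cM_{\rm d}q$ is the term of $\partial_x\partial_y\cG q$ in which the derivatives hit the first two factors. Its kernel is $w$. In each term of the \emph{off-diagonal part} $\cM_{\rm o}q$, some $z_i$ is set equal to $x$ or $y$. For fixed $x-y$, such a term is the trace of $w$ on a plane on which $z_i$ is a translate of another variable. We bound it by the supremum over $z_i$, and use $H^{5/3}(\R^3)\subset L^\infty$ and \eqref{eq:gain}. This gives
\begin{equation}\label{eq:off}
\|\cM_{\rm o}q\|_\nu\lesssim\|\langle p\rangle^{5/3}w\|_{L^2}\lesssim\|\langle p\rangle^{7/6}q\|_\nu .
\end{equation}

For $q_1$ we have $\nu q_1=N^{-1}Dj$. Compare \eqref{eq:w} with \eqref{eq:D}, using $|e^{-\mu|r|}-1|\le\mu|r|$. We obtain
\[
\|\cM_{\rm d}q_1-(1-f)j\|_\nu\lesssim N^{-1}(\kappa\|j\|_{L^2}+\|j\|_{H^1}).
\]
Together with \eqref{eq:off} and \eqref{eq:j}, this proves the second claim.

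If $m=1$, the planes just considered have the form $X=z\pm r/2+\text{const}$, where $(r,X,z)$ are the arguments of $w$. We may therefore take the supremum over $X$ instead of $z$. This gives $\|\cM_{\rm o}q\|_\nu\lesssim\|\langle p_X\rangle^{5/3}w\|_{L^2}$, and so $\|\cM_{\rm o}\Pi^\perp\|\lesssim\kappa^{5/3}\kappa^{-1/2}$. The operator $\cM_{\rm d}$ commutes with $\Pi$. Hence $\Pi\cM\Pi^\perp=\Pi\cM_{\rm o}\Pi^\perp$, and the third claim follows by taking adjoints.
\end{proof}

\subsection{Estimate for the Three-body Part}

\begin{lemma}\label{lem:three}
We have $\Pi Z=Z$, $\Pi q_2=q_2$ and
\begin{equation}\label{eq:STM}
Z=\Pi s-\Pi\cM q_2,\qquad\|q_2\|_\nu\lesssim N^{-1/2}\varrho,\qquad\|\dot q_2\|_\nu\lesssim N^{-1/3}+\varrho .
\end{equation}
Moreover $\varrho\lesssim N^{1/6}$, and \eqref{eq:rho} holds.
\end{lemma}

\begin{proof}
The range of $M$ lies in that of $\Pi$, and $\Pi$ commutes with $\tilde\vartheta$. This gives the first two identities. Let $Z'=Z-\Pi s$. By \eqref{eq:Z}, $Z'$ is in the domain of $M^{-1}$ and
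\[
M^{-1}Z'+\Pi_M\tilde\vartheta Z'=-\Pi_M\tilde\vartheta\,\Pi s .
\]
Thus $Z'=-M\tilde\vartheta Z=-\Pi\cM q_2$. The bound on $q_2$ follows from $R=\eps/N$.

Put $G=\Pi_M\tilde\vartheta\,\Pi s$, so that $\eps Z=\eps\Pi s-(\cK-\tilde b)^{-1}G$. By \eqref{eq:s}, $G$ and its derivatives in $t$ and, in Case I, in $b$ are $O(N^{1/6})$. Since $\|(\cK-\tilde b)^{-1}\|\le\eta^{-1}=\sqrt N$, we get $\varrho\lesssim N^{1/6}$. Next,
\[
\partial_t(\eps Z)=\eps\Pi\dot s-(\cK-\tilde b)^{-1}\dot G-\dot b\,(\cK-\tilde b)^{-2}G ,
\]
and $\|(\cK-\tilde b)^{-1}G\|_\nu\lesssim\sqrt N\varrho+N^{1/6}$. Hence $\|\partial_t(\eps Z)\|_\nu\lesssim N^{2/3}+N\varrho$. As $q_2=N^{-1}\tilde\vartheta\,\eps Z$, the bound on $\dot q_2$ follows.

For a fixed vector $G_0$, the spectral theorem gives
\[
\int_\R\|(\cK-b-i\eta)^{-1}G_0\|_\nu^2\,db=\frac\pi\eta\|G_0\|_\nu^2 .
\]
In Case I, write $G(b)$ as its value at the left end of $I$ plus the integral of $\partial_bG$. Minkowski's inequality then gives
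\[
\int_I\|(\cK-\tilde b)^{-1}G\|_\nu^2\,db\lesssim\eta^{-1}N^{1/3}=N^{5/6}.
\]
In Case II we argue in the same way with $t$ in place of $b$, and change variables using $|b'|\gtrsim1$. Dividing by $N$ proves \eqref{eq:rho}.
\end{proof}

By Lemmas \ref{lem:green} and \ref{lem:three} and the bounds on $q_1$,
\begin{equation}\label{eq:S}
\sqrt N\|S\|+\|\dot S\|\lesssim\kappa^{-1/2}(1+\varrho)\lesssim N^{-1/20}+\varrho .
\end{equation}
In particular $\|S\|\lesssim N^{-1/3}$.

\subsection{Estimate for the Contact Part}

By \eqref{eq:rules} and \eqref{eq:GM}, $a_xa_y\Psi=[\cA(x,y)]_{N-2}$ with
\[
\cA=\big(N\phi(x)\phi(y)+k_0+J\big)(1+S)+m_x\partial_yS+m_y\partial_xS-\cM q_1-\cM q_2 ,
\]
where
\[
J=\sqrt N\big(\phi(x)(k\zeta)(y)+\phi(y)(k\zeta)(x)\big)+(k\zeta)(x)(k\zeta)(y)+k_1(x,y).
\]
On $|r|\le R$ we have $N\phi(X)^2+k_0=Nf\phi(X)^2$. With the identity in \eqref{eq:STM}, we find there that
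\begin{equation}\label{eq:A}
\cA=Nf\phi(X)^2(1+S)+fj+Z+B_0,
\end{equation}
where
\begin{align*}
B_0={}&N\big(\phi(x)\phi(y)-\phi(X)^2\big)(1+S)+\big(JS+m_x\partial_yS+m_y\partial_xS\big)\\
&+(J-j-s)+\big((1-f)j-\cM q_1\big)+\Pi^\perp s-\Pi^\perp\cM q_2 .
\end{align*}
We estimate the six terms in $\|\cdot\|_\nu$.

The first is $O(NR^2)$, by Taylor's formula and symmetry in $r$. The second is $O(\sqrt N\|S\|)$ by \eqref{eq:poly}, because $\|J\|_\nu+\sup_x\|m_x\|\lesssim\sqrt N$.

In the third term we separate the degrees. In degree one the contributions of $k_0$ cancel. What remains involves only $k_1\in H^2$, and it is $O(\sqrt N(R+\Lambda^{-2}))$. In degree two, \eqref{eq:k1} and \eqref{eq:k2} give $O(R^{1/2}+\Lambda^{-1/2})$. In degree zero we use $H^2\subset C^{1/2}$ in the variable $r$ and $\|k_1-k_1^\flat\|_{H^{5/3}}\lesssim\Lambda^{-1/3}$. They give $O(R^{1/2}+\Lambda^{-1/3})$.

The fourth term is $O(N^{-1/18})$ by Lemma \ref{lem:green}, and the fifth is $O(N^{-2/5})$ by \eqref{eq:slow}. The sixth is $O(\kappa^{7/6}N^{-1/2}\varrho)$ by Lemmas \ref{lem:green} and \ref{lem:three}. With \eqref{eq:S}, we conclude that
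\[
\|B_0\|_\nu\lesssim N^{-1/20}+\varrho .
\]

Now multiply \eqref{eq:A} by $V_N=R\vartheta\nu$. Since $NV_Nf=D$ and $\vartheta=\tilde\vartheta+i\eps\eta$,
\begin{equation}\label{eq:VA}
V_N\cA=D\phi(X)^2(1+S)+\nu(q_1+q_2)+R\nu B,\qquad B=\vartheta B_0+i\eps\eta Z .
\end{equation}
We have $\eps\eta\|Z\|_\nu=\varrho$, so $B$ satisfies the bound in \eqref{eq:res}.

Finally, $RN|f|\lesssim1$ on $|r|\le R$, and $R\|Z\|_\nu=N^{-1/2}\varrho$. Hence \eqref{eq:A} and Lemma \ref{lem:proj} give $R|\Psi|_\nu\lesssim R\|\cA\|_\nu\lesssim1$.

\subsection{Estimate for the Remaining Part}

We use the identity
\begin{equation}\label{eq:Wdot}
W^*i\dot W=\sqrt N\big(a^*(i\dot\phi)+a(i\dot\phi)\big)+N\langle\phi,i\dot\phi\rangle .
\end{equation}
Together with \eqref{eq:c} and \eqref{eq:S}, it shows that $\|\dot\Psi\|\lesssim N$. This completes the proof of \eqref{eq:more}. Together with the equation for $\phi$, it also gives
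\[
\Big(i\partial_t+\sum_j\Delta_{x_j}\Big)\Psi=\Big[i\dot S-\cL S+\sqrt N\int\bar h\,\partial_xS+(1+S)E_*\Big]_N,
\]
where
\[
E_*=i\dot K-\cL K+\sqrt N\int h\,\zeta_x+\sqrt N\int\bar h\,(k\zeta)+Ng\int|\phi|^4+\frac{i\dot c}c .
\]
The interaction applied to $\Psi$ is $\frac12\iint a_x^*a_y^*[V_N\cA]_{N-2}$. We insert \eqref{eq:VA}. The term with $B$ is the last term of the equation in \eqref{eq:res}. In the other terms we use \eqref{eq:rules}, and the identity
\[
-\cL S-\frac12\iint\nu(q_1+q_2)\zeta_x\zeta_y=\kappa^2S .
\]
We arrive at the equation in \eqref{eq:res}, with
\begin{equation}\label{eq:E}
E=i\dot S+\kappa^2S+\sqrt N\int\bar h\,\partial_xS+(1+S)E_0-\cE(q_1)-\cE(q_2).
\end{equation}
Here
\begin{align*}
E_0&=E_*-\frac12\iint D\phi(X)^2\tilde\zeta_x\tilde\zeta_y,\\
\cE(q)&=\sqrt N\iint\nu\,\bar\phi(y)\,\zeta_x\,q+\frac N2\iint\nu\,\bar\phi(x)\bar\phi(y)\,q .
\end{align*}
The first three terms of \eqref{eq:E} are $O(N^{-1/20}+\varrho)$ by \eqref{eq:S}. We claim that $E_0$ and $\cE(q_1)$ are both close to
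\[
Y=\sqrt N\int\bar h\,(k\zeta)+2g\int|\phi|^2\zeta_x(k\zeta)(x)+\frac g2\int\bar\phi^2\big((k\zeta)(x)^2+k_1(x,x)\big).
\]

Consider $E_0$ and expand $\tilde\zeta_x\tilde\zeta_y$. By \eqref{eq:ric}, the quadratic part of $E_0$ equals that of $Y$ up to $O(R^{1/2})$. In the linear part,
\[
\sqrt N\int h\,\zeta_x-\sqrt N\iint D\phi(X)^2\bar\phi(y)\zeta_x=O(\sqrt NR).
\]
In the constant part, $\frac N2\iint D\phi(X)^2\bar\phi(x)\bar\phi(y)=\frac{Ng}2\int|\phi|^4+O(NR^2)$, and we use \eqref{eq:c}. Thus $\|E_0-Y\|\lesssim N^{-1/2}$.

Consider $\cE(q_1)$, where $\nu q_1=N^{-1}Dj$. Its first term is $\int\zeta_xF(x)\,dx$ with
\[
F(x)=N^{-1/2}\int D(r)\,\bar\phi(x-r)\,j(x-r/2)\,dr .
\]
By \eqref{eq:k1} and \eqref{eq:k2}, $F(x)$ equals $2g|\phi(x)|^2(k\zeta)(x)$ up to $O(N^{-1/2}+R^{1/2}+\Lambda^{-1/2})$ in $L^2_x$. The second term of $\cE(q_1)$ is $\frac g2\int\bar\phi^2j+O(\sqrt NR)$. Here we remove the symbols $\flat$ from $j$. In degree one this costs $O(\sqrt N\Lambda^{-2})$, by the last bound in \eqref{eq:k2} and $h\in H^2$. In the other degrees it costs $O(\Lambda^{-1/3})$. Thus $\|\cE(q_1)-Y\|\lesssim N^{-2/9}$, which proves the claim.

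Since $\|Y\|\lesssim\sqrt N$, it follows that
\[
\|(1+S)E_0-\cE(q_1)\|\lesssim N^{-2/9}+\sqrt N\|S\|\lesssim N^{-1/20}+\varrho .
\]

It remains to treat $\cE(q_2)$. Its first term is $O(\sqrt N\|q_2\|_\nu)$ by \eqref{eq:poly}. In the second, $q_2=\Pi q_2$ is paired with the smooth function $\phi(x)\phi(y)$. The part of this function with frequency above $\kappa$ in $X$ is $O(\kappa^{-5})=O(N^{-1/2})$. Hence
\[
\|\cE(q_2)\|\lesssim\sqrt N\|q_2\|_\nu\lesssim\varrho .
\]
This proves the bound on $E$ and completes the proof of Proposition \ref{prop:main}. \qed

\appendix

\section{The Two-body Problem and the Quasi-free State}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:two}]
Let $y_\lambda$ solve $-2y''+(V-\lambda v)y=0$ on $(0,\infty)$, with $y(0)=0$ and $y'(0)=1$. It is analytic in $\lambda$ with values in $C^1[0,1]$, and $y_\lambda(\rho)=\alpha_0(\lambda)+\alpha_1(\lambda)\rho$ for $\rho\ge1$. The resonance means that $\alpha_1(0)=0\ne\alpha_0(0)$. For small $\lambda$ put $F_\lambda(x)=y_\lambda(|x|)/(\alpha_0|x|)$. Then $F_0=f_*$, and $F_\lambda=|x|^{-1}+\alpha_1/\alpha_0$ for $|x|\ge1$. Green's identity for $F_\lambda$ and $f_*$ gives
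\[
8\pi\frac{\alpha_1}{\alpha_0}=-\lambda\int vf_*F_\lambda=:-\frac{64\pi^2\lambda}{\Gamma(\lambda)} .
\]
The function $\Gamma$ is analytic near $0$, and $\Gamma(0)=1$ by the normalization of $v$.

Take $\lambda=\eps b$ and $f(r)=(\alpha_0/\alpha_1)F_\lambda(r/R)$. Then $\scat(V_N)=-R\alpha_0/\alpha_1$. This gives $g_N=\Gamma(\eps b)/b$ and $\eps f=-\frac{g_N}{8\pi}F_{\eps b}(\cdot/R)$, and the bounds follow. Finally, $N(1-f)$ solves $-2\Delta(N(1-f))=D$ and equals $g_N/(8\pi|r|)$ for $|r|\ge R$. This proves \eqref{eq:D}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ric}]
Let $\omega_\infty(r)=g\chi(|r|)/(8\pi|r|)$ and $k_0^\infty=-\omega_\infty(r)\phi(X)^2$. Let $\Phi$ be the operator of multiplication by $g\phi^2$, with kernel $g\,\delta(r)\phi(X)^2$. We first solve
\begin{equation}\label{eq:ricinf}
i\dot k^\infty=\fh k^\infty+k^\infty\fh+k^\infty\bar\Phi k^\infty+\Phi,\qquad k^\infty(0)=\chi(|r|/\ell)\,k_0^\infty(0),
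\end{equation}
in the form $k^\infty=k_0^\infty+k_1$. Note that $\|k^\infty(0)\|_{L^2}\le C_0\ell^{1/2}\le\frac12$ for small $\ell$, and that $k_1(0)\in H^2$.

The difference $-2\Delta\omega_\infty-g\delta$ is smooth and compactly supported. Hence
\[
F_0=(-i\partial_t-\Delta_x-\Delta_y)k_0^\infty+g\,\delta(r)\phi(X)^2
\]
is bounded in $C^1_tL^2$. Equation \eqref{eq:ricinf} reads
\begin{equation}\label{eq:k1eq}
i\dot k_1=-(\Delta_x+\Delta_y)k_1+F_0+2g\big(|\phi(x)|^2+|\phi(y)|^2\big)k^\infty+k^\infty\bar\Phi k^\infty .
\end{equation}
The terms after the Laplacian define a $C^1$ map of $(t,k_1)\in\cI\times L^2$ into $L^2$. For such a perturbation of a unitary group, data in the domain of the generator give a classical solution, which persists while its norm stays bounded \cite[\S6.1]{Pazy}. So $k_1\in C_tH^2\cap C^1_tL^2$ locally in time, and $k_1$ is symmetric by uniqueness.

For an a priori bound, let $\xi(t)\in L^2(\R^3)$ solve $-i\dot\xi=(\fh+\bar\Phi k^\infty)\xi$. By \eqref{eq:ricinf}, $\xi'=k^\infty\xi$ solves $i\dot\xi'=\fh\xi'+\Phi\xi$. This computation is justified in the interaction picture, where all the operators are bounded. The derivatives of $\|\xi\|^2$ and $\|\xi'\|^2$ both equal $-2\im\langle\xi,\bar\Phi\xi'\rangle$. Therefore
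\[
\|\xi(t)\|^2-\|k^\infty(t)\xi(t)\|^2\ge\tfrac34\|\xi(0)\|^2 .
\]
The map $\xi(0)\mapsto\xi(t)$ is onto, so $\|k^\infty\|_{\rm op}\le1$. This in turn gives $\|\xi(t)\|\le e^{C|t|}\|\xi(0)\|$, and hence $\|k^\infty\|_{\rm op}^2\le1-\frac34e^{-2C|t|}$.

The nonlinearity in \eqref{eq:k1eq} is now bounded in $L^2$ by $C(1+\|k_1\|_{L^2})$. Thus $k_1$ exists on $\cI$ and is bounded in $L^2$. Gronwall's inequality for the differentiated equation bounds $\dot k_1$ in $L^2$. The equation itself then bounds $k_1$ in $H^2$.

It remains to pass to $k=k^\infty+(\omega_\infty-\omega)\phi(X)^2$. Since $D$ is radial and $\int D=g$, Newton's theorem shows that $\omega_\infty-\omega$ is supported in $|r|\le R$. This function and its time derivative are $O(R^{1/2})$ in $L^2$, and $-2\Delta(\omega_\infty-\omega)=g\delta-D$. Thus \eqref{eq:ricinf} implies \eqref{eq:ric}, and the other bounds carry over to $k$ for large $N$.
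\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:proj}]
We first show that for every vector $\Xi$ in Fock space and every $n$,
\begin{equation}\label{eq:14}
\|P_nW\Xi\|\le2N^{-1/4}\|(\cN+1)^{1/2}\Xi\| .
\end{equation}
This is a version of an estimate in \cite{CLS}. Factor the Fock space into the mode $\phi$ and its orthogonal complement, and expand the second factor in eigenvectors of the particle number. This reduces \eqref{eq:14} to the case of a single mode.

In that case, let $c_n$ be the components of $W\Xi$. The sequences $\sqrt{n+1}\,c_{n+1}-\sqrt Nc_n$ and $\sqrt n\,c_{n-1}-\sqrt Nc_n$ are the components of $Wa\Xi$ and $Wa^*\Xi$. Subtracting the second, taken at $n+1$, from the first gives $(\sqrt{n+1}+\sqrt N)(c_{n+1}-c_n)$. Hence
\[
\sup_n|c_n|^2\le2\|c_n\|_{\ell^2}\|c_{n+1}-c_n\|_{\ell^2}\le2N^{-1/2}\|\Xi\|\big(\|a\Xi\|+\|a^*\Xi\|\big),
\]
which proves \eqref{eq:14}.

For $\lambda>0$ with $\lambda^2\|k\|_{\rm op}<1$, we have the standard formula
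\begin{equation}\label{eq:det}
\|\lambda^{\cN}e^K\Omega\|^2=\det(1-\lambda^4k^*k)^{-1/2}.
\end{equation}
By Lemma \ref{lem:ric}, this is uniformly bounded for some fixed $\lambda>1$. So all moments of $\cN$ in $e^K\Omega$ are bounded, and $\|(\cN+1)Fe^K\Omega\|\lesssim\|F\|$. With \eqref{eq:14} and $|c|\lesssim N^{1/4}$, this proves the first claim. The second follows in the same way, because the second quantization of $1-|\phi\rangle\langle\phi|$ commutes with $W$ and $P_N$ and is bounded by $\cN$.

Finally, $c(0)P_NW\Omega=\phi_0^{\otimes N}$ at $t=0$. For small $\ell$, formula \eqref{eq:det} with $\lambda=2$ gives
\[
\|(\cN+1)^{1/2}(e^K-1)\Omega\|\le C_0\|k(0)\|_{L^2}.
\]
The last claim now follows from \eqref{eq:14} and Lemma \ref{lem:ric}.
\end{proof}

\end{document}
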